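\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Ok}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sym}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{Witt equivalence for finitely generated fields\\ of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a finitely generated field of characteristic zero which is not a number field.
We prove that the Witt ring of $F$ determines $F$ up to isomorphism.
For the function field of a curve, we use a quadratic residue symbol to recover the $p$-adic points of the curve, and then its algebraic structure.
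The general case follows by restriction to curves.
As a consequence, $F$ is also determined by its Milnor $K$-theory modulo $2$, and by its maximal pro-$2$ Galois group.
\end{abstract}

\section{Introduction}

In \cite{GM}, G\l adki and Marshall showed that two finitely generated fields with isomorphic Witt rings have matching Abhyankar valuations.
This gave them necessary conditions for two such fields to be \emph{Witt equivalent}, that is, to have isomorphic Witt rings.
For example, let $K$ and $K'$ be number fields such that $K(t)$ and $K'(t)$ are Witt equivalent.
Then $K$ and $K'$ are Witt equivalent (see also \cite{Kop}) and their class groups have the same $2$-rank.
As far as we know, the classification up to Witt equivalence has remained open, even for the fields $K(t)$ and for function fields of conics over $\Q$ (see \cite{GMconics}).

For number fields the classification is known, by work of Perlis, Szymiczek, Conner and Litherland \cite{PSCL}.
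It is very coarse: there are only finitely many classes in each degree.
We settle all other finitely generated fields of characteristic zero, and for those the Witt ring loses no information.
A Witt equivalence is given by a so-called Harrison map between the groups of square classes (Definition~\ref{harrison}), and our result is the following:

\begin{thm}\label{main}
Let $F$ and $F'$ be finitely generated fields of characteristic zero, with $F$ transcendental over $\Q$.
Every Harrison map $F^*/F^{*2}\to F'^*/F'^{*2}$ is induced by a unique field isomorphism $F\to F'$.
In particular, $W(F)\cong W(F')$ if and only if $F\cong F'$.
\end{thm}

The theorem also belongs to birational anabelian geometry.
Pop \cite{Pop94,Pop00} proved that infinite finitely generated fields are determined by their absolute Galois groups, up to inseparable extensions.
Bogomolov and Tschinkel \cite{BT} and Cadoret and Pirutka \cite{CP} reconstructed function fields of transcendence degree at least $2$ from integral Milnor $K$-theory.
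Topaz \cite{Top} worked modulo a prime $\ell$, with additional data.
A recent preprint \cite{OAI} obtains the reconstruction from $K_1/\ell$ and $K_2/\ell$ alone, in transcendence degree at least $2$ over an algebraically closed field.
Corollary~\ref{galois} is the arithmetic counterpart for $\ell=2$, and it includes curves over number fields.
It shows that a quotient of exponent $4$ of the absolute Galois group already determines the field.
We do not use any of these reconstruction theorems, and we do not treat positive characteristic.

Our proof uses a residue symbol similar to one in the work of Degroote and Demeyer \cite{DD} on Hilbert's Tenth Problem.
Over a $p$-adic field, they use the residue of a Pfister form as a Legendre symbol for polynomials.
This symbol depends only on the square class of a value of the polynomial, and hence only on a dominant term.
They can therefore build auxiliary irreducible polynomials with prescribed symbols, and in this way they detect a valuation by quadratic forms.
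We use the same kind of symbol, at all odd primes of a number field, to detect the $p$-adic topologies on a curve.

Section~\ref{defs} collects the results which we quote, and three lemmas.
In section~\ref{symbol} we introduce the symbol.
We deduce that a Harrison map between function fields of curves gives homeomorphisms between their spaces of $p$-adic points.
Comparing different primes then shows that it respects linear equivalence.
Section~\ref{algebraic} is the heart of the paper: on any given finite set of closed points, the correspondence comes from an isomorphism of curves.
In section~\ref{reconstruction} we obtain Theorem~\ref{main}, first for curves and then in general.

\section{Definitions}\label{defs}

We refer to \cite{Lam} for quadratic forms.
We write $F^*/2$ for $F^*/F^{*2}$, and we often denote an element and its square class by the same letter.
We write $(a,b)=0$ if the Pfister form $\langle1,-a\rangle\langle1,-b\rangle$ is isotropic.
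For fixed $a$, the classes $b$ with $(a,b)=0$ form a group.

\begin{defi}\label{harrison}
A \emph{Harrison map} is a group isomorphism $\phi:F^*/2\to F'^*/2$ such that $\phi(-1)=-1$, and such that $(a,b)=0$ if and only if $(\phi a,\phi b)=0$.
\end{defi}

By Harrison's criterion (see \cite{PSCL}), the rings $W(F)$ and $W(F')$ are isomorphic if and only if a Harrison map exists.

\begin{thm}[\cite{PSCL}]\label{pscl}
Let $\psi$ be a Harrison map between number fields $L$ and $L'$.
There is a bijection $w\mapsto w'$ between their non-complex places such that $a$ is a square in $L_w$ if and only if $\psi(a)$ is a square in $L'_{w'}$.
\end{thm}

Let $F$ be finitely generated of transcendence degree $d$ over $\Q$.
Its \emph{constants} are the elements which are algebraic over $\Q$.
We call a valuation $\nu$ on $F$ \emph{geometric} if it is trivial on $\Q$ and, for some $r$, its value group is isomorphic to $\Z^r$ and its residue field $\kappa(\nu)$ is finitely generated of transcendence degree $d-r$.
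Let $U_\nu$ and $T_\nu$ be the images in $F^*/2$ of the units and of the principal units.
Then $U_\nu/T_\nu=\kappa(\nu)^*/2$, and $U_\nu$ has index $2^r$.

\begin{thm}[{\cite[\S7]{GM}}]\label{gm}
Let $\phi$ be a Harrison map between finitely generated fields $F$ and $F'$ of characteristic zero.
Then $F$ and $F'$ have the same transcendence degree.
There is a bijection $\nu\mapsto\nu'$ between their geometric valuations such that $\phi(U_\nu)=U_{\nu'}$ and $\phi(T_\nu)=T_{\nu'}$.
The induced map $\kappa(\nu)^*/2\to\kappa(\nu')^*/2$ is a Harrison map.
\end{thm}

In \cite{GM}, the bijection is given for all Abhyankar valuations with infinite residue field.
It respects the geometric ones, because these are the valuations having a refinement whose residue field is a number field, and a number field is not Witt equivalent to a global field of positive characteristic.

All curves with a given function field are taken to be smooth and projective.
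Let $C$ be a geometrically connected curve over a number field $K$.
A closed point $P$ \emph{splits} at a prime $v$ if $v$ splits completely in $K(P)$.
A reduced effective divisor splits at $v$ if all its points do.

\begin{thm}[{Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB}}]\label{mb}
The points of $C(K_v)$ which lie over a closed point that splits at $v$ are dense in $C(K_v)$.
\end{thm}

\begin{thm}[{Serre \cite{Se71}, see also \cite[\S3]{Stoll}}]\label{serre}
Let $A$ be an abelian variety over a number field $N$, let $\Sigma$ be a set of primes of $N$ of density $1$, and let $m\geq1$.
There exist a finite set $S\subset\Sigma$ and a neighbourhood $U$ of $0$ in $\prod_{w\in S}A(N_w)$ such that $A(N)\cap U\subseteq mA(N)$.
\end{thm}

\begin{thm}[Carlitz \cite{Car}]\label{carlitz}
Let $p$ be an odd prime and let $\chi$ be the quadratic character of $\F_p$.
A permutation $\beta$ of $\F_p$ which fixes $0$ and $1$ and satisfies $\chi(\beta x-\beta y)=\chi(x-y)$ for all $x,y$ is the identity.
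\end{thm}

We also use two classical theorems.
The first is Hilbert's irreducibility theorem \cite[Ch.~3]{SeTopics}, including the following form.
Given a finite extension $N/K$ and finitely many irreducible finite covers of $\PP^r_N$, the points of $\PP^r(K)$ over which each cover has an integral fibre are dense in $\PP^r(K_v)$.
The second is the theorem of de Franchis: in characteristic zero, a variety has only finitely many dominant rational maps to a given curve of genus at least $2$.

In the next two lemmas, $F$ is finitely generated of transcendence degree $d\geq1$ over $\Q$.

\begin{lem}\label{separate}
Let $a,b\in F^*$, with $b$ not a square in $F(\sqrt a)$.
There is a discrete geometric valuation at which $a$ and $b$ are units, the residue of $a$ is a square and the residue of $b$ is not.
\end{lem}

\begin{proof}
Write $F_1=F(\sqrt a)=F(t)$ with $t$ transcendental over $\Q$.
Complete $t$ to a transcendence basis by $t_2,\dots,t_d\in F$, and put $k=\Q(t_2,\dots,t_d)$.
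By Hilbert's theorem, the place $t=c$ of $k(t)$ is inert in $F_1(\sqrt b)$ for infinitely many $c\in k$.
Let $\nu_c$ be its extension to $F_1$.
For almost all of these $c$, both $a$ and $b$ are units at $\nu_c$, and then the residue of $b$ is not a square.
If $F_1\neq F$, let $\tilde t$ be the conjugate of $t$ over $F$.
For almost all $c$ we have $\nu_c(t-\tilde t)=0$, so conjugation moves $\nu_c$.
Hence the restriction of $\nu_c$ to $F$ splits in $F_1$, and it has the required properties.
\end{proof}

\begin{lem}\label{unique}
Let $u,u_1\in F$ with $u$ non-constant.
If $(u-c)(u_1-c)$ is a square for all $c\in\Q$, then $u=u_1$.
\end{lem}

\begin{proof}
View $F$ as a function field in one variable over a subfield over which $u$ is transcendental.
Suppose $u\neq u_1$.
For almost all $c$, the zeros of $u-c$ are simple and are not zeros or poles of $u-u_1$.
The product has order $1$ at such a zero.
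\end{proof}

The last lemma provides our auxiliary divisors.

\begin{lem}\label{aux}
Let $C/K$ have genus $g$, and let $D$ be a divisor of degree $n\geq2g+1$.
Let $N/K$ be finite, let $\Gamma$ be an integral curve (possibly singular) with a finite map of degree $e$ to $C_N$, and let $\Delta\subset(C\times C)_{\Qbar}$ be closed of dimension at most $1$.
For each prime $v$, the divisors $H\in|D|(K)$ with the following properties are dense in $|D|(K_v)$:
\begin{enumerate}
\item[(a)] $\Gamma$ has $ne$ geometric points above $H$, and they are conjugate over $N$;
\item[(b)] no pair of distinct geometric points of $H$ lies on $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The pairs $(H,\gamma)\in|D|\times\Gamma$ with $\gamma$ above $H$ form a projective bundle over $\Gamma$.
This is an irreducible cover of $|D|_N$ of degree $ne$, so Hilbert's theorem gives (a).
Any two points impose independent conditions on $|D|$.
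Hence the divisors violating (b) lie in a closed subset of dimension at most $\dim|D|-1$.
\end{proof}

\section{A residue symbol at $p$-adic points}\label{symbol}

In this section and the next, $F=K(C)$ and $F'=K'(C')$, where $C$ and $C'$ are geometrically connected curves over number fields.
We fix a Harrison map $\phi:F^*/2\to F'^*/2$.
For $h\in F^*$, we write $h'$ for any representative of $\phi(h)$.
Everything we prove also applies to $\phi^{-1}$.

Theorem~\ref{gm} gives a bijection $P\mapsto P'$ on closed points, with
\begin{equation}\label{parity}
\ord_P h\equiv\ord_{P'}h' \pmod 2.
\end{equation}
It also gives Harrison maps from $K(P)$ to $K'(P')$, which send $h(P)$ to $h'(P')$ whenever both orders are zero.
We extend $P\mapsto P'$ additively to a map $H\mapsto H'$ on divisors.

\begin{lem}\label{constants}
The map $\phi$ restricts to an isomorphism $\psi:K^*/2\to K'^*/2$.
\end{lem}

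\begin{proof}
Let $A\subset F^*/2$ consist of the classes with even order at all closed points.
By \eqref{parity}, $\phi$ maps $A$ onto the corresponding group for $F'$.
The subgroup $K^*/2$ has finite index in $A$, since the quotient embeds in the $2$-torsion of the Picard group.
It suffices to show that $a\in A$ lies in $K^*/2$ if and only if $(a,b)=0$ for infinitely many $b\in A$.

If $a$ is constant, the norms from $K(\sqrt a)$ give infinitely many such $b$.
Otherwise, $F(\sqrt a)$ is the function field of a geometrically connected double cover of $C$.
For almost all odd primes $v$ of $K$, both curves have good, geometrically connected reduction.
For almost all $v$, we thus get an unramified extension of $v$ to $F$ at which $a$ is a unit with non-square residue.
If $b\in K^*$ and $(a,b)=0$, then $v(b)$ is even for all these $v$.
This leaves finitely many $b\in K^*/2$, and hence finitely many $b\in A$.
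\end{proof}

\begin{defi}
A prime $v$ of $K$ is \emph{admissible} if it has odd residue characteristic and $C(K_v)\neq\emptyset$.
For $x\in C(K_v)$ and $h\in F^*$ without a zero or pole at $x$, we define
\[
\sym hx=h(x)\in K_v^*/2.
\]
We let $X_v\subset C(K_v)$ be the dense subset from Theorem~\ref{mb}.
\end{defi}

If $t$ is a local parameter at $x$, this symbol records the second residue forms at $x$ of all Pfister forms $\langle1,-a\rangle\langle1,-h\rangle\langle1,-t\rangle$ with $a\in K_v^*$.
Taking $-a$ to be a uniformizer gives the symbol of \cite{DD} at a rational point.
The symbol is locally constant in $x$, by Hensel's Lemma.

\begin{prop}\label{primes}
We have $[K(P):K]=[K'(P'):K']$ for all $P$.
There is a bijection $v\mapsto v'$ between the admissible primes, such that $\psi$ induces isomorphisms $\psi_v:K_v^*/2\to K'^*_{v'}/2$, and $P$ splits at $v$ if and only if $P'$ splits at $v'$.
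For each $v$ there is a bijection $\beta:X_v\to X'_{v'}$, sending the points over $P$ to the points over $P'$, such that
\begin{equation}\label{compat}
\psi_v\sym hx=\sym{h'}{\beta x}
\end{equation}
whenever both sides are defined.
\end{prop}

\begin{proof}
A point $x\in X_v$ is a pair $(P,w)$, where $P$ splits at $v$ and $w$ is a place of $K(P)$ over $v$.
Theorem~\ref{pscl} gives a place $w'$ of $K'(P')$.
Its completion has four square classes, so $w'$ is finite of odd residue characteristic.
Let $v'$ be the prime of $K'$ below it.

Let $Q_v\subset K^*/2$ be the group of local squares at $v$, which has index $4$.
Then $\psi(Q_v)$ consists of the constants which are squares at $w'$.
It contains $Q_{v'}$, and comparing indices gives $\psi(Q_v)=Q_{v'}$.
By weak approximation, this equation determines $v'$ from $v$, and $v$ from $v'$.
It also defines $\psi_v$.

In particular $v'$ does not depend on $w$, so $K'(P')$ has at least $[K(P):K]$ places over $v'$.
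Every $P$ splits at some admissible prime, by Chebotarev's theorem.
Hence $[K'(P'):K']\geq[K(P):K]$ for all $P$, and equality holds by symmetry.
It follows that $P'$ splits at $v'$, so $v'$ is admissible and we can put $\beta x=(P',w')$.
The same construction for $\phi^{-1}$ gives the inverse maps.

Finally, choose $a\in K^*$ such that $h(x)/a$ is a square in $K_v$.
Then $h'(\beta x)/\psi(a)$ is a square in $K'_{v'}$, which is \eqref{compat}.
\end{proof}

\begin{prop}\label{homeo}
The map $\beta$ extends to a homeomorphism $C(K_v)\to C'(K'_{v'})$, which still satisfies \eqref{compat}.
\end{prop}

\begin{proof}
Let $(x_j)$ and $(\tilde x_j)$ be sequences in $X_v$ with the same limit $x\in C(K_v)$.
Suppose that $\beta x_j\to y$ and $\beta\tilde x_j\to\tilde y$ with $y\neq\tilde y$.
Choose $h'\in F'^*$ such that $h'(y)$ is a non-zero square and $h'(\tilde y)$ is a non-square.
If $x$ lies over a closed point $P$, we also require $\ord_{P'}h'=0$.
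This is possible by Riemann--Roch, since a Riemann--Roch space over $K'$ is dense in its extension to $K'_{v'}$.

By \eqref{parity}, the class $\phi^{-1}(h')$ has a representative $h$ without a zero or pole at $x$.
For large $j$, the symbols of $h$ at $x_j$ and $\tilde x_j$ agree, while those of $h'$ at $\beta x_j$ and $\beta\tilde x_j$ differ.
This contradicts \eqref{compat}.

Since $C'(K'_{v'})$ is compact and $X_v$ is dense, it follows that $\beta$ extends continuously.
So does $\beta^{-1}$.
Equation \eqref{compat} extends because both sides are locally constant.
\end{proof}

A priori, $\phi$ only respects divisor classes modulo $2$.
Using two disjoint sets of primes, we now remove this restriction.

\begin{thm}\label{linear}
Let $H_0$ and $H_1$ be linearly equivalent reduced effective divisors on $C$.
Then $H_0'$ and $H_1'$ are linearly equivalent.
\end{thm}

\begin{proof}
We may assume $H_0\neq H_1$.
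Let $H_i$ be the divisor of a section $s_i$ of a line bundle, and for $c\in K$ let $H_c$ be the divisor of $(1-c)s_0+cs_1$.
Let $J'$ be the Jacobian of $C'$.
Let $N/K'$ be a finite Galois extension containing the residue fields of the points of $H_0'$ and $H_1'$.
Let $\Sigma$ be the set of odd primes of $N$ with local degree $1$ over $K'$, which has density $1$.
If $v'$ lies below a prime of $\Sigma$, then $H'_0$ and $H'_1$ split at $v'$.
Hence $v'$ is admissible, and $H_0$ and $H_1$ split at the corresponding prime $v$.

Fix $m\geq1$.
Apply Theorem~\ref{serre} twice, to get $(S_0,U_0)$ and $(S_1,U_1)$ such that $S_0$ and $S_1$ lie over disjoint sets of primes of $K'$.
These correspond to disjoint sets $V_0$ and $V_1$ of primes of $K$.
Choose $c\in K$ close to $0$ at the primes of $V_0$ and close to $1$ at the primes of $V_1$.

At $v\in V_i$, the divisor $H_c$ consists of distinct $K_v$-points close to those of $H_i$.
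By Propositions~\ref{primes} and~\ref{homeo}, $H_c'$ consists of $K'_{v'}$-points close to those of $H_i'$.
If the approximation is good enough, the class of $H_c'-H_i'$ therefore lies in $U_i$, and hence in $mJ'(N)$.
Subtracting, we find that the class of $H_0'-H_1'$ lies in $mJ'(N)$.
This holds for all $m$ and $J'(N)$ is finitely generated, so the class is zero.
\end{proof}

\section{Algebraicity of the local homeomorphisms}\label{algebraic}

We need one lemma for genus $0$ and one for genus $1$.

\begin{lem}\label{blocks}
Let $p$ be odd, and let $k'$ be a local field of characteristic zero and odd residue characteristic, with maximal ideal $\m'$.
Let $\theta:\Q_p^*/2\to k'^*/2$ be a group isomorphism.
Let $\beta:\Q_p\to k'$ be a bijection fixing $0$ and $1$, such that $\beta x-\beta y$ has square class $\theta(x-y)$ for all $x\neq y$.
Then $k'$ has residue field $\F_p$, and $\beta x\equiv x\pmod{\m'}$ for all $x\in\Z_p$.
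\end{lem}

\begin{proof}
Let $k$ be either of the two fields, with valuation $v$, valuation ring $\Ok$, maximal ideal $\m=(\pi)$ and residue field $\F_q$.
Call $B\subseteq k$ a \emph{block} if, for each $z\notin B$, the square class of $z-b$ is the same for all $b\in B$.
Balls are blocks by Hensel's Lemma, and $\beta$ gives a bijection on blocks.

We claim that a block $B$ containing $0$ and $1$ contains $\Ok$.
Let $b\in B\cap\Ok$, and choose $b_1\in\{0,1\}$ such that $b-b_1$ is a unit.
If $v(z-b)=1$, then $z-b$ and $z-b_1$ have different square classes, so $z\in B$.
In particular $b+\pi\in B$.
If $v(z-b)\geq2$, comparing $z-(b+\pi)$ with $z-b_1$ again gives $z\in B$.
So $B\cap\Ok$ is the preimage of a set $\overline B\subseteq\F_q$.
This set contains $0$, $1$ and the $(q-1)/2$ elements $z$ for which $z(z-1)$ is a non-square.
But if some $z\in\F_q$ were outside $\overline B$, all $z-b$ with $b\in\overline B$ would have the same quadratic character, and $\overline B$ would have at most $(q-1)/2$ elements.
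This proves the claim.

Affine maps preserve blocks.
Hence the smallest block containing two points is the smallest ball containing them.
So $\beta$ maps $\Z_p$ onto the valuation ring of $k'$, and it induces a bijection between the residue fields.
Since $\theta(1)=1$, this bijection preserves the quadratic character of differences.
Now apply Theorem~\ref{carlitz}.
\end{proof}

The second lemma is an elliptic version of the $p$-adic six exponentials theorem.
The proof is the classical one (see \cite{Lang} and \cite{Se66}), and we include it for completeness.

\begin{lem}\label{transc}
Let $E$ and $E'$ be elliptic curves over a number field $N\subset\Q_p$.
Let $\beta$ be an analytic homomorphism from an open subgroup $U$ of $E(\Q_p)$ to $E'(\Q_p)$.
Suppose that there are five $\Z$-independent points $y\in U\cap E(N)$ with $\beta y\in E'(N)$.
Then near the origin, the graph of $\beta$ lies on an algebraic curve.
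\end{lem}

\begin{proof}
Let $t$ and $t'$ be $N$-rational local parameters at the origins.
For large $r$, the functions $f(z)=t(\exp(p^rz))$ and $\tilde f(z)=t'(\beta\exp(p^rz))$ belong to the ring $\Z_p\langle z\rangle$ of restricted power series.
After replacing the five points by multiples, they correspond to $z_1,\dots,z_5\in p\Z_p$.
Put
\[
\Lambda(M)=\Big\{\sum n_jz_j : 0\leq n_j<M\Big\}.
\]
This set has $M^5$ elements.
On it, $f$ and $\tilde f$ take values in $N$ of logarithmic height $O(M^2)$.
Siegel's lemma gives a non-zero $R\in\Z[X,Y]$, of degree $O(M^{5/2})$ and logarithmic height $O(M^{9/2})$, such that $G=R(f,\tilde f)$ vanishes on $\Lambda(M)$.

Suppose $G\neq0$.
Then $G$ has finitely many zeros in $\Z_p$, so there is a largest $M_1\geq M$ such that $G$ vanishes on $\Lambda(M_1)$.
Take $z_0\in\Lambda(M_1+1)$ with $G(z_0)\neq0$.
In $\Z_p\langle z\rangle$, the series $G$ is divisible by $\prod_{\zeta\in\Lambda(M_1)}(z-\zeta)$.
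Hence $v_p(G(z_0))\geq M_1^5$.
On the other hand, $G(z_0)\in N^*$ has height $O(M_1^{9/2})$, so $v_p(G(z_0))=O(M_1^{9/2})$.
For large $M$ this is impossible, so $G=0$.
\end{proof}

Let $g$ and $g'$ be the genera of $C$ and $C'$.

\begin{thm}\label{finite}
Let $D$ be a reduced effective divisor on $C$ of degree $n\geq4\max(g,g')+3$.
There exist embeddings of $K$ and $K'$ in $\Qbar$ and an isomorphism $\alpha:C_{\Qbar}\to C'_{\Qbar}$ such that, for every closed point $P$ of $D$, the geometric points of $P$ are mapped onto those of $P'$.
\end{thm}

\begin{proof}
By symmetry we may assume $g\leq g'$.
There are infinitely many odd primes $p$ for which $K$ has a prime $v$ with $K_v=\Q_p$ at which $D$ splits.
Take such a $v$ and put $k'=K'_{v'}$.
Let $x_1,\dots,x_n\in C(\Q_p)$ be the points of $D$.
Then the $x_i'=\beta x_i$ are the points of $D'$.
We will see that $k'$ has residue characteristic $p$, so that both $K$ and $K'$ embed in $\Qbar\subset\Qbar_p$.
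It then suffices to find $\alpha$ with $\alpha(x_i)=x'_i$ for all $i$.

\medskip\noindent\textbf{Case 1: $g'=0$.}

Here $C(\Q_p)$ and $C'(k')$ are projective lines.
Let $x,y,a,b,e\in C(\Q_p)$ be distinct.
Approximate $a+e$ and $b+e$ by $K$-rational members $H_1$ and $H_2$ of the anticanonical system, and let $h\in F^*$ have divisor $H_1-H_2$.
Divisors of degree $0$ on $C'$ are principal.
By \eqref{parity}, we can therefore choose $h'$ with divisor $H_1'-H_2'$.
Equation \eqref{compat} says that $\psi_v$ sends $h(x)/h(y)$ to $h'(\beta x)/h'(\beta y)$.
Passing to the limit, we see that $\psi_v$ sends the square class of the cross-ratio of $x,y,a,b$ to that of $\beta x,\beta y,\beta a,\beta b$.

Choose coordinates in which $x_1,x_2,x_3$ and $x_1',x_2',x_3'$ are $\infty,0,1$.
Taking $b=\infty$ shows that the square class $(\beta x-\beta a)/\psi_v(x-a)$ does not depend on $x$.
It is symmetric in $x$ and $a$, because $\psi_v(-1)=-1$.
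So it is constant, and $x=1$, $a=0$ shows that it is trivial.
Hence Lemma~\ref{blocks} applies.

Let $\mathcal R$ and $\mathcal R'$ be the sets of all conjugates over $\Q$ of cross-ratios of four distinct geometric points of $D$, respectively $D'$.
These finite sets do not depend on $p$.
Choose $p$ so large that the elements of $\mathcal R$, and the non-zero elements of $\mathcal R-\mathcal R'$, are units at all primes over $p$.
For $i\geq4$ we have $x_i\in\mathcal R$ and $x_i'\in\mathcal R'$, and Lemma~\ref{blocks} gives $x_i'\equiv x_i\pmod{\m'}$.
So $x_i'=x_i$.
The isomorphism which sends $x_1,x_2,x_3$ to $x_1',x_2',x_3'$ is the required $\alpha$.

\medskip\noindent\textbf{Case 2: $g'\geq1$.}

\emph{Step 1: $\beta$ is analytic near each $x_i$.}
Let $\omega$ and $\omega'$ be column vectors whose entries form bases of the regular differentials on $C$ and $C'$.
For $y$ near $x_i$ and $z$ near $x_i'$, termwise integration defines
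\[
\lambda_i(y)=\int_{x_i}^y\omega\in\Q_p^g,\qquad \lambda'_i(z)=\int_{x'_i}^z\omega'\in k'^{g'}.
\]
The logarithm of a Jacobian is injective near the origin.
So for $y_i$ near $x_i$, the divisor $\sum y_i$ is equivalent to $D$ if and only if $\sum\lambda_i(y_i)=0$, and likewise on $C'$.
Now $|D|(K)$ is dense in $|D|(\Q_p)$, and $|D'|(K')$ is dense in $|D'|(k')$.
By continuity, Theorem~\ref{linear} for $\phi$ and for $\phi^{-1}$ gives
\begin{equation}\label{abel}
\sum_i\lambda_i(y_i)=0\iff\sum_i\lambda'_i(\beta y_i)=0.
\end{equation}
The right hand side does not hold identically, so $g\geq1$.

Any $2g-1$ distinct points contain $g$ points imposing independent conditions on the regular differentials.
So there are disjoint $g$-element subsets $I_1,I_2,I_3$ of $\{1,\dots,n\}$ such that each map
\[
(y_i)_{i\in I_j}\mapsto a=\sum_{i\in I_j}\lambda_i(y_i)
\]
is a local isomorphism onto a neighbourhood of $0$ in $\Q_p^g$.
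Put $L_j(a)=\sum_{i\in I_j}\lambda_i'(\beta y_i)$.
These maps are continuous and vanish at $0$.
Keeping $y_i=x_i$ for the remaining indices, \eqref{abel} gives
\[
L_1(a)+L_2(b)+L_3(-a-b)=0
\]
for small $a$ and $b$.
Setting $a=0$ and then $b=0$, we find that the $L_j$ all equal one additive map $L$ near $0$.
Given $i$, choose $j$ with $i\notin I_j$, and move only $y_i$ and the points indexed by $I_j$.
Then \eqref{abel} gives
\begin{equation}\label{lin}
\lambda_i'(\beta y)=L(\lambda_i(y))\qquad\text{for $y$ near $x_i$.}
\end{equation}

The same argument for $\beta^{-1}$ yields a local inverse of $L$.
So the topological groups $\Q_p^g$ and $k'^{g'}$ are locally isomorphic.
Hence $k'$ is an extension of $\Q_p$ and $g=g'[k':\Q_p]$.
Since $g\leq g'$, we get $g=g'$ and $k'=\Q_p$.
Being continuous and additive, $L$ is given by an invertible matrix.
Since $\lambda_i'$ is an immersion, \eqref{lin} shows that $\beta$ is analytic near $x_i$, with $\beta^*\omega'=L\omega$.

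\smallskip
\emph{Step 2: near each $x_i$, the graph of $\beta$ lies on an algebraic curve.}
If $g\geq2$, the non-constant function $\omega_1'/\omega_2'$ pulls back to the rational function $(L\omega)_1/(L\omega)_2$, which proves the assertion.

Let $g=1$, and take $x_i$ and $x_i'$ as origins.
By \eqref{lin}, $\beta$ is a homomorphism on an open subgroup $U$.
The points of $X_v$ and their images are algebraic.
By Lemma~\ref{transc}, it is enough to find five independent points in $X_v\cap U$.
Let $N\subset\Q_p$ be a number field containing $K$ over which $x_i$ and the points found so far are defined.
Only finitely many torsion points have degree at most $n^2$ over $N$.
Lemma~\ref{aux} gives $H\in|D|(K)$ close to $D$, irreducible over $N$, such that no two distinct points of $H$ differ by one of these torsion points.
Let $y\in X_v\cap U$ be the point of $H$ near $x_i$.
If a non-zero multiple of $y$ were defined over $N$, then $y$ and another point of $H$ would differ by such a torsion point.
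So $y$ is independent of the earlier points, as required.

\smallskip
\emph{Step 3: construction of $\alpha$.}
Since $\beta$ is analytic, its graph near $x_i$ lies on a single irreducible curve $\Gamma_i\subset(C\times C')_{\Qbar_p}$.
This curve dominates both factors and contains infinitely many algebraic points.
So all $\Gamma_i$ are defined over a number field $N\supseteq KK'$.
Let $\Delta\subset C\times C$ be the one-dimensional set of pairs $(y,\tilde y)$ such that $(y,z)\in\Gamma_1$ and $(\tilde y,z)\in\Gamma_k$ for some $z$ and some $k$.

Apply Lemma~\ref{aux} to $\Gamma_1$ and $\Delta$, to get $H=\sum y_i$ with each $y_i$ close to $x_i$.
The points of $\Gamma_1$ above $H$ are conjugate over $N$, and one of them is $(y_1,\beta y_1)$.
Since $H'=\sum\beta y_i$ is defined over $K'$, each of them has the form $(y_j,\beta y_k)$.
We also have $(y_k,\beta y_k)\in\Gamma_k$.
So $(y_j,y_k)\in\Delta$, which forces $j=k$.

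Thus $(y_j,\beta y_j)$ is the only point of $\Gamma_1$ above $y_j$.
By property (a), $\Gamma_1$ has degree $1$ over $C$.
It is therefore the graph of a morphism $\alpha$, with $\alpha(y_j)=\beta y_j$ for all $j$.
Letting $H$ tend to $D$ gives $\alpha(x_j)=x_j'$.
The same argument for $\beta^{-1}$ shows that $\Gamma_1$ has degree $1$ over $C'$, so $\alpha$ is an isomorphism.
\end{proof}

\section{Reconstruction of the field}\label{reconstruction}

The uniqueness in Theorem~\ref{main} follows from Lemma~\ref{unique}: two isomorphisms inducing $\phi$ agree on all non-constant elements, and these generate the field.
We now prove existence, starting with curves.

\begin{thm}\label{curves}
Theorem~\ref{main} holds in transcendence degree $1$.
\end{thm}

\begin{proof}
For a given $D$, there are only finitely many choices of the embeddings and of $\alpha$ in Theorem~\ref{finite}, because a curve with at least three marked points has finitely many automorphisms.
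These non-empty finite sets decrease as $D$ grows.
So there is one choice for which $\alpha$ maps every closed point $P$ onto $P'$.
Let $\sigma=(\alpha^{-1})^*:\Qbar(C)\to\Qbar(C')$.

Let $f\in F$ be non-constant.
The divisors of $\sigma f$ and $\sigma(f-1)$ are defined over $K'$.
So $\sigma f=au$ and $\sigma(f-1)=a_1u_1$, with $u,u_1\in F'$ and $a,a_1\in\Qbar^*$.
We have $au-a_1u_1=1$, where $u$ and $u_1$ are linearly independent over $\Qbar$.
Since $F'$ and $\Qbar$ are linearly disjoint over $K'$, it follows that $a\in K'$.
Hence $\sigma(F)\subseteq F'$, and equality holds by symmetry.

For $h\in F^*$, the elements $\sigma h$ and $h'$ are squares in the completions at exactly the same closed points of $C'$.
By Lemma~\ref{separate}, they have the same square class.
\end{proof}

From now on, $F$ and $F'$ have transcendence degree $d\geq2$, and $K'$ is the field of constants of $F'$.
By a \emph{curve valuation} we mean a geometric valuation whose residue field has transcendence degree $1$.
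These are the geometric valuations for which $U_\nu$ has index $2^{d-1}$, so they correspond under Theorem~\ref{gm}.
By Theorem~\ref{curves}, the residual Harrison map at a curve valuation $\nu$ is induced by an isomorphism $\sigma_\nu:\kappa(\nu)\to\kappa(\nu')$.
A bar denotes a residue.

\begin{lem}\label{nonconstant}
Let $f\in F$ be non-constant, let $c_1\neq c_2$ be rational numbers, and let $\nu$ be a curve valuation.
Suppose that $\phi(f-c_i)$ is represented by a unit $u_i$ at $\nu'$, and that none of $\bar u_1$, $\bar u_2$, $\bar u_1\bar u_2$ is a constant times a square.
Then $f$ is a unit at $\nu$ and $\bar f$ is non-constant.
\end{lem}

\begin{proof}
If $\nu(f)<0$, then $(f-c_1)/(f-c_2)\in T_\nu$, so $\bar u_1\bar u_2$ is a square.
If $\nu(f)\geq0$ and $\bar f$ is constant, then some $\bar f-c_i$ is a non-zero constant.
In that case $\bar u_i$ has the square class of the constant $\sigma_\nu(\bar f-c_i)$.
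\end{proof}

The next proof passes from solutions on curves to a solution on the whole variety, in the spirit of \cite{GHMS}.

\begin{prop}\label{lift}
For every non-constant $f\in F$, there is a unique non-constant $u\in F'$ such that $\phi(f-c)=u-c$ in $F'^*/2$ for all $c\in\Q$.
\end{prop}

\begin{proof}
Uniqueness is Lemma~\ref{unique}.
Let $u_c\in F'^*$ represent $\phi(f-c)$.
Choose $c_1\neq c_2$ such that each $f-c_i$ has order $1$ at some discrete geometric valuation.
By Theorem~\ref{gm}, none of $u_{c_1}$, $u_{c_2}$, $u_{c_1}u_{c_2}$ is a constant times a square.
For a finite set $T\subset\Q$ with $c_1,c_2\in T$ and $|T|\geq5$, consider the system
\begin{equation}\label{system}
u-c=u_c\,y_c^2\qquad(c\in T)
\end{equation}
in the unknowns $u$ and $y_c$.
A solution gives a point on a quadratic twist of the curve $y^2=\prod_{c\in T}(u-c)$, which has genus at least $2$.
By de Franchis' theorem, there are only finitely many solutions in $F'$ with $u$ non-constant.
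Since the possible $u$ decrease as $T$ grows, it suffices to find one for each $T$.

Let $X\subset\PP^M_{K'}$ be a smooth projective model of $F'$.
Let $B$ be a dense open subset of the space of $(d-1)$-tuples of hyperplanes, and let $\mathcal D\to B$ be the family of the corresponding sections of $X$.
The function field of $\mathcal D$ is purely transcendental over $F'$.
By Bertini's theorems, we can shrink $B$ so that the following hold for all $b\in B$: the fibre $D_b$ is a smooth geometrically connected curve; the $u_c$ with $c\in T$ restrict to non-zero functions on $D_b$; and $u_{c_1}$, $u_{c_2}$, $u_{c_1}u_{c_2}$ are geometrically non-squares on $D_b$.

Let $b\in B(K')$.
A regular system of parameters of $X$ at the generic point of $D_b$ defines a curve valuation $\nu'$ with residue field $K'(D_b)$.
By Lemma~\ref{nonconstant}, $f$ has non-constant residue at $\nu$.
So the restriction of \eqref{system} to $D_b$ has a solution with the non-constant function $u=\sigma_\nu(\bar f)$.

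Now consider any geometric fibre $D_b$, and a solution on it with $u$ of degree $e>0$.
For $c\in T$, the zeros of $u-c$ have even order, except at zeros and poles of $u_c$.
The Riemann--Hurwitz formula gives
\[
(|T|/2-2)\,e\leq\text{a constant independent of } b.
\]
So the solutions with $u$ non-constant, viewed as maps $D_b\to(\PP^1)^{|T|+1}$, have bounded degree.
They are therefore parametrized by a $B$-scheme $\mathcal M$ of finite type.
Its fibres are finite by de Franchis' theorem.
After shrinking $B$, the reduced scheme $\mathcal M$ is finite \'etale over $B$.

We have seen that $\mathcal M$ has a $K'$-point above every point of $B(K')$.
Since $B$ is rational, Hilbert's theorem shows that some component of $\mathcal M$ has degree $1$ over $B$.
So \eqref{system} has a solution in $K'(\mathcal D)$, with $u$ non-constant on the generic fibre.
A curve of positive genus acquires no new points in a purely transcendental extension.
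Hence $u\in F'$, and then also $y_c\in F'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{curves} we may assume $d\geq2$.
For non-constant $f\in F$, let $\sigma f$ be the element $u$ from Proposition~\ref{lift}.
The same construction for $\phi^{-1}$ shows that $\sigma$ is a bijection between the non-constant elements.

Let $\nu'$ be a curve valuation at which $u=\sigma f$ is a unit with non-constant residue.
For almost all $c\in\Q$, the zeros of $\bar u-c$ are simple.
So Lemma~\ref{nonconstant} shows that $f$ is a unit at $\nu$ with non-constant residue.
Then $\bar u-c$ and $\sigma_\nu(\bar f)-c$ have the same square class for all $c\in\Q$.
By Lemma~\ref{unique},
\begin{equation}\label{residues}
\overline{\sigma f}=\sigma_\nu(\bar f).
\end{equation}

Suppose that $R(f_1,\dots,f_k)=0$, where the $f_i$ are non-constant and $R$ is a polynomial over $\Q$.
Suppose that $R(\sigma f_1,\dots,\sigma f_k)\neq0$.
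A general curve section of $X$ gives a curve valuation $\nu'$ at which this element is a unit and all $\sigma f_i$ have non-constant residues.
By \eqref{residues}, the residue of this unit is $\sigma_\nu(R(\bar f_1,\dots,\bar f_k))=0$, which is absurd.

So $\sigma$ preserves all polynomial relations.
The non-constant elements generate $F$ as a ring, so $\sigma$ extends to an isomorphism $F\to F'$.
Taking $c=0$ in Proposition~\ref{lift} shows that it agrees with $\phi$ on the non-constant elements.
These generate $F^*$ as a group, so $\sigma$ induces $\phi$.
\end{proof}

Let $G$ be the absolute Galois group of $F$, and put $G^{(2)}=G^2[G,G]$ and $G^{(3)}=(G^{(2)})^2[G^{(2)},G]$, taking closed subgroups.
The quotient $\mathcal G_F=G/G^{(3)}$ has exponent dividing $4$.
Its connection with the Witt ring is due to Min\'a\v c and Spira \cite{MS}.

\begin{cor}\label{galois}
Let $F$ and $F'$ be finitely generated transcendental extensions of $\Q$.
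The following are equivalent:
\begin{enumerate}
\item $F\cong F'$;
\item the maximal pro-$2$ Galois groups of $F$ and $F'$ are isomorphic;
\item the profinite groups $\mathcal G_F$ and $\mathcal G_{F'}$ are isomorphic;
\item there are isomorphisms $K_i^M(F)/2\to K_i^M(F')/2$ for $i=1,2$, compatible with the product;
\item $W(F)\cong W(F')$.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (1) implies the other statements, and (2) implies (3).
By Theorem~\ref{main}, (5) implies (1).

By Kummer theory, $F^*/2$ is the group of continuous homomorphisms $\mathcal G_F\to\F_2$.
We have $(a,b)=0$ if and only if the characters of $a$ and $b$ are the superdiagonal entries of a homomorphism from $G$ to the unipotent upper triangular $3\times3$ matrices over $\F_2$.
Such a homomorphism factors through $\mathcal G_F$.
We also have $(a,b)=0$ if and only if $\{a,b\}=0$ in $K_2^M(F)/2$.
So each of (3) and (4) gives an isomorphism $\phi:F^*/2\to F'^*/2$ which respects the relation $(a,b)=0$ in both directions.

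From $(a,-a)=0$ for all $a$, we get $(b,-\phi(-1))=0$ for all $b\in F'^*$.
If $-\phi(-1)$ were not a square, Lemma~\ref{separate} would give a discrete valuation at which it is a unit with non-square residue, and a uniformizer $b$ would violate this relation.
So $\phi$ is a Harrison map, and Theorem~\ref{main} gives (1).
\end{proof}

\end{document}
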